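\documentclass[12pt,leqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\su}{\subseteq}
\newcommand{\sm}{\setminus}
\newcommand{\pa}{\partial}
\newcommand{\e}{\epsilon}

\begin{document}

\title[Homology at the thresholds of the upper model]{The homology of random simplicial complexes at the thresholds of the multi-parameter upper model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
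The homology of a random complex in the multi-parameter upper model is known, by work of Farber--Nowik and of Kogan, when a certain exponent $\beta$ is not an integer. We treat the remaining parameters. If $\beta=k\geq2$ is an integer, then asymptotically almost surely the reduced integral homology is free and lies in dimensions $k-1$ and $k$. The first of these Betti numbers is asymptotic to an explicit multiple of $n^k$, and the second has a Poisson limit.

More generally, we find the limiting Betti numbers over every field throughout the window in which the critical dimension changes, and a sharp threshold for torsion. For the Linial--Meshulam complex this extends the Linial--Peled theorem to all fields. It also proves the torsion conjecture of \L uczak and Peled below the critical density and disproves it above.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Fix $r\geq0$, and let $p_0,\dots,p_r$ be probabilities depending on $n$. Select each $i$-simplex on the vertex set $\{0,\dots,n\}$ with probability $p_i$, independently, and call the resulting hypergraph $X$. The members of $X$ and their faces form a simplicial complex $Y$. This is the \emph{multi-parameter upper model} of \cite{fmn}. When $p_{r-1}=1$ it is the Linial--Meshulam complex $Y_r(n,p_r)$. We write a.a.s.\ for ``with probability tending to $1$ as $n\to\infty$''.

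Farber and Nowik \cite{fn} considered $p_i=n^{-\alpha_i}$ with $\alpha_i\in[0,\infty]$, and put
$$\beta_i=i+1-\alpha_i,\qquad \beta=\max_i\beta_i .$$
If $\beta<0$ then $Y$ is a.a.s.\ empty. If $\ell<\beta<\ell+1$ for an integer $\ell\geq0$, their main theorem says that a.a.s.\ $Y$ has a full $(\ell-1)$-skeleton, $\tilde H_j(Y;\Z)=0$ for $j<\ell$, and $b_\ell(Y)$ is asymptotic to an explicit multiple of $n^\beta$. It also bounds the higher Betti numbers. Kogan \cite{ko} then proved that $Y$ a.a.s.\ collapses to dimension $\lfloor\beta\rfloor$, so that those higher Betti numbers vanish.

These results leave open the walls $\beta=k\in\Z$, across which the critical dimension jumps from $k-1$ to $k$. There they imply that the homology is confined to dimensions $k-1$ and $k$, but they give neither Betti number and do not exclude torsion. We determine the homology on the walls. We do so by studying the whole window in which a $(k-1)$-simplex lies in a bounded expected number of members of $X$. (The denser window, where this number is logarithmic and cohomology in dimension $k-1$ disappears, is treated in \cite{cdks}.)

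For $Y_k(n,c/n)$ the real Betti numbers were found by Linial and Peled \cite{lp}, together with the critical density $c_k^*$ at which $b_k$ becomes of order $n^k$. Extensions appear in \cite{ka,me1}. These works use spectral measures and concern characteristic $0$. Our argument works over any field, and to our knowledge its conclusion in positive characteristic is new even for $Y_k(n,c/n)$. \L uczak and Peled \cite{lup} conjectured that for $k\geq2$ the group $H_{k-1}(Y_k(n,p);\Z)$ is a.a.s.\ torsion-free whenever $|np-c_k^*|$ is bounded away from $0$. We show that this is true below $c_k^*$ and false for every constant value of $np$ above $c_k^*$.

Several ingredients come from earlier work. Frozen coordinates, pinning, interpolation and the Aizenman--Sims--Starr scheme \cite{ass} were used by Coja-Oghlan, Erg\"ur, Gao, Hetterich and Rolvien \cite{cr} to find the rank of sparse random matrices. Their setting does not include boundary matrices, since the faces of a random simplex are not independent. We get around this by pinning whole vertex stars, by thinning the $(k-1)$-simplices, and by two supermodularity inequalities. The exclusion of cores of intermediate size extends a theorem of Aronshtam, Linial, \L uczak and Meshulam \cite{allm}. Determinant bounds are used to handle all primes at once in \cite{hkp,lup}, and the device of following only the primes that divide one minor appears in \cite{nw}. Our small source of $2$-torsion is akin to the one found by M\'esz\'aros \cite{me2} in determinantal hypertrees.

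\section{Definitions and statement of results}\label{statement}

Fix $k\geq1$. We call the $(k-1)$-simplices on $\{0,\dots,n\}$ \emph{sites}. Let $\cS$ be the set of sites, $\cS(Q)$ the set of sites contained in a vertex set $Q$, and $\cT$ the set of simplices of dimensions $k,\dots,r$. For $k\leq i\leq r$ put
$$N=\binom{n+1}{k},\quad N_i=\binom{n+1-k}{i+1-k},\quad M_i=\binom{i+1}{k},\quad m_i=\binom{i}{k}.$$
Thus a site lies in $N_i$ simplices of dimension $i$, and there are $NN_i/M_i$ such simplices in all. Our standing assumption is
\begin{equation}\label{window}
N_ip_i\to c_i\in[0,\infty)\qquad\text{for } k\leq i\leq r .
\end{equation}
The probabilities $p_0,\dots,p_{k-1}$ are arbitrary. We write
$$c=\sum_i c_i,\qquad \kappa=\sum_i(i+1-k)c_i .$$

\begin{dfn}
Let $\F$ be a field. For $S\su\cS$ let $z(S)$ be the dimension of the space of reduced $(k-1)$-cycles over $\F$ supported on $S$. Let $z_i(w)$ be the expectation of $z(S)$ when $S$ contains each site of one fixed $i$-simplex independently with probability $w$. This is a polynomial, and $z_i(1)=m_i$. Define
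$$\Phi_\F(w)=\sum_{i=k}^r\frac{c_i}{M_i}z_i(w),\qquad
\psi(w)=w+(1-w)\log(1-w)=\sum_{j\geq2}\frac{w^j}{j(j-1)},$$
$$\Lambda_\F=\max_{0\leq w\leq1}\big(\Phi_\F(w)-\psi(w)\big),\qquad
t_\F=\inf_{0<w\leq 1}\frac{\psi(w)}{\Phi_\F(w)},\qquad t_\Z=\min_\F t_\F .$$
\end{dfn}

The polynomial $\Phi_\F$ depends only on the characteristic of $\F$, and equals $\Phi_\Q$ for all large characteristics, so the last minimum is attained. If $c=0$ then $t_\F=\infty$. We have $\Lambda_\F\geq 0$, and $\Lambda_\F>0$ if and only if $t_\F<1$.

Our first theorem removes the hypothesis $\beta\notin\Z$ from the theorem of Farber and Nowik.

\begin{thm}\label{walls}
Let $p_i=n^{-\alpha_i}$, and assume that $\beta=k$ is a positive integer. Let $I=\{i\geq k:\beta_i=k\}$. Then (\ref{window}) holds with $c_i=1/(i+1-k)!$ for $i\in I$ and $c_i=0$ otherwise. Put
$$d=\sum_{i\in I}\frac{1}{(i+1)\,k!\,(i-k)!},\qquad
d'=\begin{cases}1/k!-d&\text{if }\alpha_{k-1}=0,\\ (1-e^{-c})/k!-d&\text{otherwise.}\end{cases}$$
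A.a.s.\ all the groups $\tilde H_j(Y;\Z)$ are free, and they vanish for $j\neq k-1,k$. Moreover:
\begin{itemize}
\item If $k\geq2$, then $b_{k-1}(Y)/n^k\to d'>0$ in probability, and $b_k(Y)$ converges in distribution to a Poisson variable with mean $\kappa^{k+2}/(k+2)!$.
\item If $k=1$, then $b_0(Y)/n\to d'+\Lambda_\Q>0$ and $b_1(Y)/n\to\Lambda_\Q$ in probability, and $\Lambda_\Q>0$ if and only if $\kappa>1$.
\end{itemize}
\end{thm}

It rests on two theorems about the whole window.

\begin{thm}\label{lln}
Assume (\ref{window}). For every field $\F$ we have, in probability,
$$\frac{b_k(Y;\F)}{N}\to\Lambda_\F,\qquad
\frac{b_{k-1}(Y;\F)}{N}+(1-p_{k-1})e^{-c}\to1-\Phi_\F(1)+\Lambda_\F .$$
For every prime $q$, the number of cyclic summands of $q$-power order in $H_{k-1}(Y;\Z)$, divided by $N$, tends in probability to $\Lambda_{\F_q}-\Lambda_\Q$.
\end{thm}

\begin{thm}\label{sharp}
Assume (\ref{window}) with $k\geq2$.
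\begin{itemize}
\item If $t_\F>1$, then $H_k(Y;\F)$ a.a.s.\ has a basis of boundaries of $(k+1)$-simplices, and $b_k(Y;\F)$ converges in distribution to a Poisson variable with mean $\kappa^{k+2}/(k+2)!$.
\item If $t_\Z>1$, then $H_{k-1}(Y;\Z)$ and $H_k(Y;\Z)$ are a.a.s.\ free.
\item If $t_\Z<1$, then $H_{k-1}(Y;\Z)$ has torsion with probability bounded away from $0$.
\end{itemize}
\end{thm}

For $Y_k(n,p)$ with $np\to c$ we have $\Phi_\F(w)=cw^{k+1}/(k+1)$ over every field. So $t_\F=c_k^*/c$, where $c_k^*=(k+1)\inf_w\psi(w)/w^{k+1}$. Taking $\F=\mathbb R$ shows that this is the constant of \cite{lp}.

\begin{cor}
Let $Y=Y_k(n,p)$ with $k\geq2$ and $np\to c<\infty$. The limits of $b_{k-1}(Y;\F)/N$ and $b_k(Y;\F)/N$ do not depend on the field $\F$. If $c<c_k^*$ then $H_{k-1}(Y;\Z)$ is a.a.s.\ torsion-free. If $c>c_k^*$ then it has torsion with probability bounded away from $0$.
\end{cor}

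Some comments on these statements:
\begin{enumerate}
\item When $\beta=0$, the complex $Y$ is a.a.s.\ a disjoint union of simplices, whose number has a Poisson limit. So Theorem \ref{walls}, with \cite{fn,ko}, covers every $\alpha\in[0,\infty]^{r+1}$. On a wall $\beta\geq2$ the dominant dimension is $\beta-1$, not $\lfloor\beta\rfloor$.
\item In the upper model the threshold can depend on the field. Let $k=3$ and $c_5>0$. The six-vertex projective plane gives $\Phi_{\F_2}>\Phi_\Q$ on $(0,1)$. Since $\Phi_\F(w)=O(w^4)$ near $0$ and $\psi'(w)\to\infty$ as $w\to 1$, the infimum defining $t_\F$, and a positive maximum $\Lambda_\F$, are attained inside $(0,1)$. Hence $t_{\F_2}<t_\Q$, and as soon as $t_{\F_2}<1$ the $2$-torsion of $H_2(Y;\Z)$ has rank of order $n^3$.
\item When $t_\F=1$, and when $k=1$ and $\Lambda_\Q=0$, we obtain only $b_k=o(n^k)$. We do not address the \L uczak--Peled conjecture for $np\to\infty$.
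\end{enumerate}

Section \ref{rank} computes the dimension of the space of $(k-1)$-boundaries and proves Theorem \ref{lln}. Section \ref{small} describes the $k$-cycles carried by few members of $X$. Sections \ref{below} and \ref{above} prove the two sides of Theorem \ref{sharp}, and Section \ref{integer} deduces Theorem \ref{walls}. The letter $C$ denotes constants depending only on $k$, $r$ and the $c_i$.

\section{Counting boundaries}\label{rank}

Fix a field $\F$ and drop it from the notation. Orient the sites and regard them as a basis of $\F^{\cS}$. For an $i$-simplex $\tau\in\cT$ let $Z_\tau\su\F^\cS$ be its space of reduced $(k-1)$-cycles, of dimension $m_\tau=m_i$. The space of $(k-1)$-boundaries of $Y$ is
$$L(X)=\sum_{\tau\in X\cap\cT}Z_\tau .$$

For any subspace $L\su\F^\cS$, call a site \emph{frozen} if it belongs to $L$. Let $F$ be the set of frozen sites, and put $F_\tau=F\cap\cS(\tau)$. We say that $L$ \emph{splits} on a vertex set $Q$ if every vector of $L$ supported on $\cS(Q)$ is supported on $F$. We have
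\begin{equation}\label{gain}
\dim(L+Z_\tau)-\dim L=m_\tau-\dim(L\cap Z_\tau)\leq m_\tau-z(F_\tau),
\end{equation}
with equality if $L$ splits on $\tau$.

For $\sigma\notin S$, the difference $z(S\cup\sigma)-z(S)$ is $1$ if $\pa\sigma$ is spanned by the boundaries of the sites of $S$, and $0$ otherwise. So it is increasing in $S$. Let $\pi_i(w)$ be the probability that it equals $1$ when $\sigma$ is a site of an $i$-simplex and $S$ contains each other site of that simplex independently with probability $w$. Then $z_i'=M_i\pi_i$, so
\begin{equation}\label{der}
\Phi'(w)=\sum_ic_i\pi_i(w).
\end{equation}
In particular $\Phi$ is convex, $\Phi'(0)=0$ and $\Phi'(1)=c$.

The two inequalities below are cases of general facts on supermodular functions \cite{lo,cv}.

\begin{lemma}\label{super}
Let $\tau$ be an $i$-simplex and $S$ a random subset of $\cS(\tau)$, with $\bP(\sigma\in S)=w_\sigma$.
\begin{enumerate}
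\item If the events $\{\sigma\in S\}$ are independent, then $\E z(S)\leq\frac1{M_i}\sum_\sigma z_i(w_\sigma)$.
\item If they are increasing events in a family of independent random variables, and all $w_\sigma$ equal $w$, then $\E z(S)\geq z_i(w)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $\E z(S)=f(\mathbf w)$, and let $\mathbf w\wedge t$ have coordinates $\min(w_\sigma,t)$. Each partial derivative $f_\sigma$ is increasing in all coordinates, and $f_\sigma(t,\dots,t)=\pi_i(t)$. Hence
$$f(\mathbf w)=\int_0^1\sum_{\sigma:\,w_\sigma>t}f_\sigma(\mathbf w\wedge t)\,dt\leq\sum_\sigma\int_0^{w_\sigma}\pi_i(t)\,dt=\frac1{M_i}\sum_\sigma z_i(w_\sigma).$$

(2) Replace the indicators $\xi_\sigma=\one\{\sigma\in S\}$, one at a time, by independent Bernoulli variables with mean $w$. At each step $z=g_0+\xi_\sigma g_1$, where $g_0,g_1$ are functions of the other indicators and $g_1$ is increasing. The Harris inequality gives $\E\xi_\sigma g_1\geq w\E g_1$, so no step increases the expectation.
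\end{proof}

Let $L_*$ be the sum of the spaces $Z_\tau$ over the points of a Poisson process on $\cT$ in which each $i$-simplex has rate $c_i/N_i$. Put $\nu_*=N-\dim L_*$.

\begin{lemma}\label{lower}
$\E\nu_*/N\geq1-\Phi(1)+\Lambda$.
\end{lemma}

\begin{proof}
Fix $a\in[0,1]$ and let $\lambda=\Phi'(a)$. For $0\leq t\leq1$ take a Poisson process with rate $tc_i/N_i$ on each $i$-simplex of $\cT$ and rate $(1-t)\lambda$ on each site. Let $L$ be spanned by the selected sites and the selected spaces $Z_\tau$. Let $\chi(t)=\E(N-\dim L)/N$, and let $w=w(t)$ be the probability that a given site is frozen. Being frozen is an increasing event, so (\ref{gain}), Lemma \ref{super}(2) and the convexity of $\Phi$ give
$$\chi'(t)\geq\lambda(1-w)+\Phi(w)-\Phi(1)\geq\lambda(1-a)+\Phi(a)-\Phi(1).$$
Now $\chi(0)=e^{-\lambda}$, and $e^{-\lambda}+\lambda(1-a)\geq1-\psi(a)$ for every $\lambda\geq 0$. Thus $\E\nu_*/N=\chi(1)\geq1-\Phi(1)+\Phi(a)-\psi(a)$.
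\end{proof}

For the opposite bound we build up the set of sites gradually. For $0<s\leq1$ take three independent objects:
\begin{itemize}
\item a set $G\su\cS$ containing each site independently with probability $s$;
\item a Poisson process $\Pi$ on $\cT$ with rate $\rho_\tau=c_is^{1-M_i}/N_i$ on each $i$-simplex $\tau$;
\item a uniformly random set $A$ of $\theta$ vertices, where $\theta$ is uniform in $\{0,\dots,T-1\}$ and $T=\lfloor\sqrt n\rfloor$.
\end{itemize}
Call $\tau\in\cT$ \emph{open} if $\cS(\tau)\su G$. Let $L=L_A\su\F^G$ be spanned by the sites of $G$ that meet $A$ and by the spaces $Z_\tau$ of the open points of $\Pi$. Put $\nu=|G|-\dim L$ and $\phi_n(s)=\E\nu/N$. Only $o(N)$ sites meet $A$, so
\begin{equation}\label{ends}
0\leq \phi_n(s)\leq s,\qquad \phi_n(1)=\E\nu_*/N+o(1).
\end{equation}

\begin{lemma}\label{split}
For fixed $u\geq k$ and any given set $Q$ of $u$ vertices, a.a.s.\ $Q\cap A=\varnothing$ and $L$ splits on $Q$.
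\end{lemma}

\begin{proof}
The first claim is clear. For the second we may, by symmetry, take $Q$ uniformly random among the $u$-sets disjoint from $A$. If $L_A$ does not split on $Q$, some vector of $L_A$ supported on $\cS(Q)$ has an unfrozen site $\sigma$ in its support. Every other site of its support lies in $G$ and meets $Q\sm\sigma$. So $\sigma$ is frozen in $L_{A\cup(Q\sm\sigma)}$ but not in $L_A$.

We bound the probability of this for a uniformly random $\sigma\in\cS(Q)$. Choose first a random site $\sigma$ and a random ordering of the vertices outside it, and let $A_j$ consist of the first $j$ of them. We may take $A=A_\theta$ and $Q\sm\sigma=A_{\theta+u-k}\sm A_\theta$. The spaces $L_{A_j}$ increase with $j$, so at most $u$ values of $\theta$ have $\sigma\in L_{A_{\theta+u-k}}\sm L_{A_\theta}$. Splitting therefore fails with probability at most $\binom uk u/T$.
\end{proof}

Now fix $s\in(0,1)$. Let $\sigma$ be a site of $\tau\in\cT$. We say that $\tau$ is \emph{active} at $\sigma$ if all its other sites are in $G$. We say that $\tau$ \emph{forces} $\sigma$ if, in addition, some vector of $Z_\tau$ supported on $F\cup\sigma$ has a nonzero coefficient at $\sigma$. Put
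$$\lambda_\sigma=\sum_{\tau\text{ forces }\sigma}\rho_\tau,\qquad w_\sigma=1-e^{-\lambda_\sigma},$$
where the sum is over all such $\tau\in\cT$. The variables $\lambda_\sigma$ are bounded uniformly in $n$ and identically distributed.

Let $\tau_0$ be a fixed simplex with $k-1\leq\dim\tau_0\leq r$, and let $D=\cS(\tau_0)$. A superscript $-$ or $+$ will mean that $G$ is replaced by $G\sm D$ or $G\cup D$. Let $\Pi_D$ be the part of $\Pi$ on simplices containing a site of $D$. It is independent of the minus system, which does not use these simplices.

\begin{lemma}\label{cavity}
Let $\tau'$ be a uniformly random $i$-simplex containing a given $\sigma_0\in D$, independent of everything else, where $k\leq i\leq r$. The following hold a.a.s.
\begin{enumerate}
\item The sets $F^-,F,F^+$ agree on $\cS(\tau')\sm\{\sigma_0\}$, and so do $G^-,G,G^+$.
\item A site $\sigma\in D$ lies in $F^+$ if and only if some point of $\Pi_D$ forces it in the minus system.
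\item If $D=\{\sigma\}$ then, summing over the points of $\Pi_D$ that are active at $\sigma$,
$$\nu^+-\nu^-=\one\{\sigma\notin F^+\}-\sum_\tau\big(m_\tau-z(F^-_\tau\cup\sigma)\big).$$
\end{enumerate}
\end{lemma}

\begin{proof}
The number of points of $\Pi_D$ is Poisson with bounded mean. A.a.s.\ these points and $\tau'$ each consist of one site of $D$, which we call the base, and of vertices outside $\tau_0$ used by none of the others. In particular they share no sites other than bases. Let $Q$ be their union with $\tau_0$. It is independent of the minus system, and its size is bounded in probability.

The minus system has the law of the original one conditioned on $G\cap D=\varnothing$, an event of probability $(1-s)^{|D|}$. So by Lemma \ref{split}, a.a.s.\ $Q\cap A=\varnothing$ and $L^-$ splits on $Q$. Then $L^+=L^-+\sum Z_\tau$, summed over the points of $\Pi_D$ active at their bases. Hence every vector of $L^+$ supported on $\cS(Q)$ has the form
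$$f+\sum_\tau\zeta_\tau,\qquad f\text{ supported on }F^-,\quad\zeta_\tau\in Z_\tau .$$

A site of $\tau'$ other than $\sigma_0$ occurs in no $\zeta_\tau$. So it is in $L^+$ only if it is in $F^-$. As $L^-\su L\su L^+$, this gives (1). If the displayed vector equals $\sigma\in D$, then each $\zeta_\tau$ is supported on $F^-$ and the base of $\tau$, and one of them has a nonzero coefficient at $\sigma$. This gives one direction of (2), and the other is immediate.

For (3), the spaces $Z_\tau$ have disjoint supports modulo the sites of $F^-\cup\sigma$. So
$$\dim(L^++\F\sigma)-\dim L^-=1+\sum_\tau\big(m_\tau-z(F^-_\tau\cup\sigma)\big).$$
Finally $|G^+|=|G^-|+1$ and $\dim(L^++\F\sigma)=\dim L^++\one\{\sigma\notin F^+\}$.
\end{proof}

We will use two consequences. First, $\lambda_{\sigma_0}$ is the sum over $i$ of $c_is^{1-M_i}$ times the conditional probability that $\tau'$ forces $\sigma_0$. So (1) gives
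\begin{equation}\label{stable}
\E|\lambda_\sigma-\lambda_\sigma^-|\to0\qquad(\sigma\in D).
\end{equation}
Second, in the minus system a simplex can force at most one site of $D$. Given that system, the events in (2) that $\sigma$ is forced by a point of $\Pi_D$ are therefore independent, with probabilities $w_\sigma^-$.

\begin{lemma}\label{upper}
$\limsup_n\E\nu_*/N\leq1-\Phi(1)+\Lambda$.
\end{lemma}

\begin{proof}
Differentiating with respect to the density of $G$ and the rates of $\Pi$ gives
\begin{equation}\label{diff}
\phi_n'(s)=\E(\nu^+-\nu^-)+\sum_i\frac{c_i(M_i-1)}{M_i}\,
\E\big[\dim(L+Z_{\tau_i})-\dim L\ \big|\ \tau_i\text{ open}\big].
\end{equation}
Here $D=\{\sigma\}$, and $\tau_i$ is a fixed $i$-simplex. Since $\nu^+-\nu^-\leq1$, we have $\phi_n'(s)\leq C$ for all $s$ and $n$. By (\ref{ends}) and Fatou's lemma, it is enough to show that $\limsup_n\phi_n'(s)\leq1-\Phi(1)+\Lambda$ for each fixed $s\in(0,1)$.

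Let $\bar z_i=\E[z(F_{\tau_i})\mid\tau_i\text{ open}]$. By (\ref{gain}) and Lemma \ref{split}, the conditional expectation in (\ref{diff}) is $m_i-\bar z_i+o(1)$.

Both sides of Lemma \ref{cavity}(3) are bounded in absolute value by $1+m_r|\Pi_D|$, so we may take expectations:
$$\E(\nu^+-\nu^-)=\E e^{-\lambda_\sigma^-}-\E\sum_{\tau\text{ active at }\sigma}\rho_\tau\big(m_\tau-z(F^-_\tau\cup\sigma)\big)+o(1).$$
By Lemma \ref{cavity}(1), apart from active simplices of expected total rate $o(1)$,
$$z(F^-_\tau\cup\sigma)=z(F^+_\tau)+\one\{\tau\text{ forces }\sigma\text{ in the minus system}\}\,\one\{\sigma\notin F^+\}.$$
An $i$-simplex containing $\sigma$ is active with probability $s^{M_i-1}$. Given that it is, the plus system has the law of the original system given that the simplex is open. Using Lemma \ref{cavity}(2) and (\ref{stable}), we obtain
$$\E(\nu^+-\nu^-)=\E(1+\lambda_\sigma)e^{-\lambda_\sigma}-\sum_ic_i(m_i-\bar z_i)+o(1).$$
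As $(1+\lambda_\sigma)e^{-\lambda_\sigma}=1-\psi(w_\sigma)$, equation (\ref{diff}) becomes
$$\phi_n'(s)=1-\E\psi(w_\sigma)-\Phi(1)+\sum_i\frac{c_i}{M_i}\bar z_i+o(1).$$

Finally take $\tau_0=\tau_i$, so that $\bar z_i=\E z(F^+_{\tau_0})$. Apply Lemma \ref{cavity}(2), then Lemma \ref{super}(1) conditionally on the minus system, and then (\ref{stable}). This gives $\bar z_i\leq\E z_i(w_\sigma)+o(1)$. Therefore
$$\phi_n'(s)\leq1-\Phi(1)+\E\big(\Phi(w_\sigma)-\psi(w_\sigma)\big)+o(1)\leq1-\Phi(1)+\Lambda+o(1).\qedhere$$
\end{proof}

\begin{prop}\label{dimL}
$\dim L(X)/N\to\Phi(1)-\Lambda$ in mean and in probability.
\end{prop}

\begin{proof}
By (\ref{window}) we can couple $X\cap\cT$ with the support of the process defining $L_*$ so that they differ in $o(N)$ simplices in expectation. One simplex changes the dimension by at most $m_r$. So Lemmas \ref{lower} and \ref{upper} give the limit of the expectation, and the Efron--Stein inequality bounds the variance by $m_r^2\,\E|X\cap\cT|=O(N)$.
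\end{proof}

A \emph{relation} of $X$ is a family of vectors $\zeta_\tau\in Z_\tau$, $\tau\in X\cap\cT$, with sum $0$. It \emph{involves} those $\tau$ for which $\zeta_\tau\neq0$. Let $R(X)$ be the space of relations. Since $\sum_{\tau\in X\cap\cT}m_\tau/N\to\Phi(1)$ in probability, we have
\begin{equation}\label{dimR}
\dim R(X)/N\to\Lambda\quad\text{in probability.}
\end{equation}
Given a relation, write $\zeta_\tau=\pa\gamma_\tau$ with $\gamma_\tau$ a $k$-chain in $\tau$. The class of the cycle $\sum\gamma_\tau$ does not depend on the choices, and we get a linear map $R(X)\to H_k(Y)$. As in \cite{fn}, call $\tau\in X\cap\cT$ \emph{$k$-good} if it shares no $k$-face with another member of $X$.

\begin{lemma}\label{onto}
The map $R(X)\to H_k(Y)$ is onto. A relation in its kernel involves no $k$-good simplex.
\end{lemma}

\begin{proof}
Every chain of $Y$ of dimension at least $k$ is a sum of chains in members of $X\cap\cT$. This gives surjectivity. If $\sum\gamma_\tau=\pa\sum\omega_\tau$, with $\omega_\tau$ a chain in $\tau$, then $\sum(\gamma_\tau-\pa\omega_\tau)=0$. For a $k$-good $\tau$ this implies $\gamma_\tau=\pa\omega_\tau$, so $\zeta_\tau=0$.
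\end{proof}

\begin{proof}[Proof of Theorem \ref{lln}]
A given $k$-simplex lies in $O(1/n)$ members of $X$ in expectation. So the expected number of members of $X\cap\cT$ that are not $k$-good is $O(N/n)$, and the first limit follows from (\ref{dimR}) and Lemma \ref{onto}.

The number $f_{k-1}$ of sites in $Y$ has expectation $(1-(1-p_{k-1})e^{-c}+o(1))N$, and variance $O(N)$ by the Efron--Stein inequality. Also $b_{k-1}=f_{k-1}-\dim L(X)-O(n^{k-1})$. This gives the second limit.

The last quantity in the theorem is the number of invariant factors of $\pa_k$ that are divisible by $q$. This is the dimension of $L(X)$ over $\Q$ minus its dimension over $\F_q$.
\end{proof}

\section{Cycles carried by few simplices}\label{small}

From here through Section \ref{above} we assume $k\geq2$. We use some elementary facts about the support of a nonzero $(k-1)$-cycle. No vertex lies in all of its sites. Each of the $k$ facets of one of its sites lies in another of its sites, so it has at least $k+1$ sites. If it has exactly $k+1$, then any two of them share a facet, and it is the boundary of a $k$-simplex.

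\begin{dfn}
A \emph{frame} of size $m$ consists of distinct $\tau_1,\dots,\tau_m\in X$ and subsets $e_j\su\tau_j$, such that each $e_j$ has at least $k+1$ vertices and each vertex of $\bigcup e_j$ lies in at least $k+1$ of the $e_j$. It is \emph{tight} if all these numbers equal $k+1$.

A \emph{bubble} is a $(k+1)$-simplex $\eta$ together with distinct members $\tau_\phi\supseteq\phi$ of $X$, one for each $k$-face $\phi$ of $\eta$. Its class is $[\pa\eta]\in H_k(Y;\F)$. Let $W$ be the number of bubbles.
\end{dfn}

\begin{lemma}\label{tight}
For fixed $m$, the expected number of frames of size $m$ that are not tight is $O(1/n)$.
\end{lemma}

\begin{proof}
A given set $e$ with $|e|\geq k+1$ lies in $O(n^{k-|e|})$ members of $X$ in expectation. So frames with $|\bigcup e_j|=v$ and $\sum|e_j|=J$ contribute $O(n^{v+km-J})$. Both $v$ and $m$ are at most $J/(k+1)$. The exponent is an integer, and it is negative unless the frame is tight.
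\end{proof}

\begin{lemma}\label{bubbles}
$W$ converges in distribution to a Poisson variable with mean $\mu=\kappa^{k+2}/(k+2)!$. A.a.s.\ the classes of the bubbles are linearly independent over every field.
\end{lemma}

\begin{proof}
Any collection of bubbles defines a frame, by assigning to each $\tau$ the union of the faces $\phi$ for which it is used. Suppose this frame is tight. If two of the bubbles share a member of $X$, they use it for the same face, so their simplices $\eta,\eta'$ share a vertex. At a shared vertex the two bubbles must use the same $k+1$ members for the same faces. Hence $\eta=\eta'$, and repeating this at another vertex shows that the bubbles coincide.

By Lemma \ref{tight}, up to $O(1/n)$ the $j$th factorial moment of $W$ thus counts tuples of bubbles with disjoint simplices $\eta$ and no common members. A given $k$-simplex lies in $(\kappa+o(1))/n$ members of $X$ in expectation. So this moment tends to $\mu^j$, which proves the first claim. We also see that a.a.s.\ no two bubbles share a member.

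Bubbles in which two members share more than $k$ vertices contribute $O(1/n)$ to $\E W$. Given that a bubble is present, the probability that some further member of $X$ shares a $k$-face with one of its members is $O(1/n)$. So a.a.s.\ all members of all bubbles are $k$-good. The class of a bubble is the image of a relation involving exactly its members, and independence follows from Lemma \ref{onto}.
\end{proof}

\begin{lemma}\label{bounded}
Fix $m_0$. A.a.s., over every field, each $k$-cycle of $Y$ carried by at most $m_0$ members of $X$ has its class in the span $U$ of the classes of the bubbles.
\end{lemma}

\begin{proof}
By Lemma \ref{tight} we may assume that all frames of size at most $m_0$ are tight. Suppose the claim fails. Choose at most $m_0$ distinct members $\tau_j$, nonempty subsets $e_j\su\tau_j$, and a $k$-cycle $\gamma$ with $[\gamma]\notin U$ in the complex $K$ generated by the $e_j$, so that $\sum|e_j|$ is minimal. Then $|e_j|\geq k+1$ for all $j$.

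Suppose a vertex $v$ lies in at most $k$ of the $e_j$. Its link in $K$ is a union of at most $k$ simplices, so by the nerve theorem it has no homology in dimension $k-1$. Write $\gamma=v*\xi+\gamma'$ with $\gamma'$ avoiding $v$. Then $\xi=\pa\omega$ for a chain $\omega$ in the link, and $\gamma+\pa(v*\omega)$ avoids $v$. This contradicts minimality.

So we have a frame, and it is tight. By minimality the $e_j$ are distinct and form the support of $\gamma$. Every vertex link supports a $(k-1)$-cycle and has $k+1$ sites, so it is the boundary of a $k$-simplex. Let $v$ have link $\pa\phi$, put $\eta=\phi\cup v$, and take $u\in\phi$. The link of $u$ contains $k\geq2$ sites of $\eta\sm u$, so it is $\pa(\eta\sm u)$. Hence $\phi\in K$, and $\eta$ gives a bubble. Subtracting a multiple of $\pa\eta$ from $\gamma$ removes one of the $e_j$, which is again a contradiction.
\end{proof}

\begin{dfn}
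A \emph{core} is a nonempty family of simplices $\tau\in\cT$ with sets $S_\tau\su\cS(\tau)$ such that:
\begin{enumerate}
\item $|S_\tau|\geq k+1$, and no vertex lies in all the sites of $S_\tau$;
\item every site in one of the $S_\tau$ is in at least two of them;
\item the intersection graph of the sets $S_\tau$ is connected.
\end{enumerate}
\end{dfn}

This notion does not refer to a field. Taking for $S_\tau$ the support of $\zeta_\tau$ and passing to connected components, we see that every relation is a sum of relations each of which involves exactly the members of a core.

\begin{prop}\label{cores}
There are $m_0$ and $\delta>0$ such that a.a.s.\ $X$ contains no core with $m$ members for any $m_0\leq m\leq\delta N$.
\end{prop}

\begin{proof}
We explore a core in such a way that a fixed proportion of its members have a vertex in a small, already known set. Consider a core with $m\geq 2$ members. Let $M=M_r$ and $\Theta=(k!Mm)^{1/k}$.

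\emph{Heavy sets.} Let $\cH_k=\bigcup S_\tau$. For $j=k-1,\dots,0$ let $\cH_j$ consist of the $j$-element vertex sets contained in more than $\Theta$ members of $\cH_{j+1}$. Then $\Theta|\cH_j|<(j+1)|\cH_{j+1}|$ unless $\cH_j$ is empty. Since $|\cH_k|\leq\Theta^k/k!$, we get $|\cH_j|<\Theta^j/j!$ for $j<k$. So $\cH_0$ is empty. Call the members of $\cH_1,\dots,\cH_{k-1}$ \emph{heavy}. There are at most $Cm^{1-1/k}$ of them. For a vertex set $V$ let $h(V)$ be the union of the inclusion-minimal heavy sets contained in $V$. The \emph{level} of a site $\sigma$ is $|h(\sigma)|$.

\emph{The exploration.} Begin with any member of the core. A site is \emph{known} once it lies in $S_\tau$ for a member $\tau$ already found. At each step take a known site $\sigma$, not yet closed, of least level, breaking ties by a fixed order. If $\sigma\in S_\tau$ for some $\tau$ not yet found, find one such $\tau$ and call $\sigma$ its \emph{parent}. Otherwise close $\sigma$. By (3) all members are found. The level of a member other than the first is the level of its parent.

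Call $\tau$, with parent $\sigma$, \emph{cheap} if there are $u\in\tau\sm\sigma$ and a non-heavy set $\rho\su\tau\sm u$ such that $\rho\cup u$ is heavy or is a previously known site. Otherwise call it \emph{plain}. Let $g$ be the number of cheap members, and $a$ the number of plain members of level $0$.

Let $\tau$ be plain with parent $\sigma$, and let $V$ be the set of vertices of the sites in $S_\tau$. Every minimal heavy subset of $V$ lies in $\sigma$, as otherwise $\tau$ would be cheap. So $h(V)=h(\sigma)$.

Suppose that $\tau$ has positive level. By (1), some $\sigma'\in S_\tau$ misses a vertex of $h(\sigma)$, and so has smaller level than $\sigma$. It was not known before, since it could not have been closed and would have been preferred to $\sigma$. By (2) it belongs to a member not yet found. So there is a next member, and its level is smaller than that of $\tau$. Levels are at most $k$, and it follows that $m-1\leq(k+1)(a+g)$.

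Suppose instead that $\tau$ has level $0$. Then $V$ has no heavy subset. No site of $S_\tau$ other than $\sigma$ was known, as otherwise $\tau$ would be cheap. So $\tau$ makes known at least $k\geq2$ new sites, all of level $0$. By (2) each of them lies in $S_{\tau'}$ for a later member $\tau'$, which must have level $0$. A plain $\tau'$ of level $0$ accounts for at most one such site, its parent. A cheap one accounts for at most $M$. Hence $2a\leq a+Mg$. Altogether $g\geq\gamma m$, where $\gamma=1/(2(k+1)(M+1))$.

\emph{The count.} A core is determined by the following record: its heavy sets, its first member with the set $S_\tau$, the type of each step (close, plain or cheap), and the pair $(\tau,S_\tau)$ found at each step. The heavy sets and the first member have at most $n^{Cm^{1-1/k}}$ possibilities. There are at most $(M+1)m$ steps, so the types and the subsets $S_\tau$ have at most $C^m$ possibilities. The parent at each step is determined by the earlier part of the record.

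For a given parent, the sum of $p_{\dim\tau}$ over all choices of $\tau$ is at most $C$. A non-heavy $\rho$ has at most $\Theta$ extensions $\rho\cup u$ that are heavy or known. So there are at most $Cn^{i-k}\Theta$ cheap choices of dimension $i$, and the sum over cheap choices is at most $C\Theta/n$. Thus for $m\leq N$ the expected number of cores in $X$ with $m$ members is at most
$$n^{Cm^{1-1/k}}\,C^m\,(m/n^k)^{\gamma m/k}.$$
If $m_0$ is large, this is at most $n^{-\gamma m/4}$ for $m_0\leq m\leq\sqrt n$ and large $n$. For $m>\sqrt n$ the first factor is $e^{o(m)}$. So if $\delta$ is small, the bound is at most $2^{-m}$ for $\sqrt n<m\leq\delta N$. The sum over $m$ tends to $0$.
\end{proof}

\section{The homology below the threshold}\label{below}

We now exclude large relations. For a family $X'\su\cT$ let $v_\F(X')$ be the number of its members involved in some relation over $\F$.

\begin{lemma}\label{delete}
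Let $X'\su\cT$ be a fixed family with $\dim R_\F(X')\leq\e\delta N/2$. Form $X''$ by deleting each member independently with probability $\e$. Then $\bP(v_\F(X'')\geq\delta N)\leq e^{-\e\delta N/8}$.
\end{lemma}

\begin{proof}
Reveal the deletions one at a time. At each step test an untested member that is involved in a relation of the current family, and stop when there is none. Each deletion lowers the dimension of the space of relations. Every member involved in a relation of $X''$ gets tested. So if $v_\F(X'')\geq\delta N$, the first $\lceil\delta N\rceil$ tests produce at most $\e\delta N/2$ deletions. Now apply Chernoff's bound.
\end{proof}

\begin{lemma}\label{few}
Let $\delta>0$. If $t_\F>1$ then $v_\F(X)<\delta N$ a.a.s. If $t_\Z>1$ then a.a.s.\ this holds for $\Q$ and all the fields $\F_q$ simultaneously.
\end{lemma}

\begin{proof}
Let $X'$ be the random subset of $\cT$ with probabilities $p_i/(1-\e)$. We may obtain $X\cap\cT$ from it by deletion as in Lemma \ref{delete}. Take $\e$ so small that the hypothesis, $t_\F>1$ or $t_\Z>1$, still holds for $X'$. The first claim follows from (\ref{dimR}) and Lemma \ref{delete}.

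Assume $t_\Z>1$. Applying the first claim to $X'$, we may assume $v_\Q(X')<\delta N$. For each $\tau\in X'$ take the boundaries of the $k$-faces through its least vertex. They form a basis of $Z_\tau$ over every field. Let $\mathbf A$ be the integer matrix with all these columns, so that $R_\F(X')$ is the kernel of $\mathbf A$ over $\F$. Let $\Delta$ be a nonzero minor of $\mathbf A$ of maximal order. By Hadamard's inequality $|\Delta|\leq(k+1)^{N/2}$.

If $q\nmid\Delta$, the kernel modulo $q$ is the reduction of the integer kernel. So $v_{\F_q}(X)\leq v_{\F_q}(X')\leq v_\Q(X')<\delta N$.

There remain the $O(N)$ primes dividing $\Delta$, and these depend only on $X'$. If the rank of $\mathbf A$ drops by $j$ modulo $q$, then $q^j\mid\Delta$. Hence
$$\dim R_{\F_q}(X')\leq\dim R_\Q(X')+\frac{N\log(k+1)}{2\log q}.$$
The last term is at most $\e\delta N/4$ for all $q$ above a constant $q_0$. Apply (\ref{dimR}) to $\Q$ and to the finitely many $\F_q$ with $q\leq q_0$. It follows that a.a.s.\ $\dim R_{\F_q}(X')\leq\e\delta N/2$ for all primes $q$ at once. Given such an $X'$, Lemma \ref{delete} bounds the probability that some $q\mid\Delta$ has $v_{\F_q}(X)\geq\delta N$ by $O(N)e^{-\e\delta N/8}$.
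\end{proof}

\begin{prop}\label{sub}
If $t_\F>1$, the classes of the bubbles a.a.s.\ form a basis of $H_k(Y;\F)$. If $t_\Z>1$, then $H_{k-1}(Y;\Z)$ and $H_k(Y;\Z)$ are a.a.s.\ free.
\end{prop}

\begin{proof}
Take $m_0,\delta$ from Proposition \ref{cores}. Assume the conclusions of that proposition and of Lemmas \ref{bubbles} and \ref{bounded}, which hold for all fields at once. Let $\F$ be any field with $v_\F(X)<\delta N$. Every relation over $\F$ is a sum of relations on cores. These cores have fewer than $\delta N$ members, and hence fewer than $m_0$. By Lemmas \ref{onto} and \ref{bounded} the bubbles span $H_k(Y;\F)$, and by Lemma \ref{bubbles} they form a basis.

The first claim now follows from Lemma \ref{few}. If $t_\Z>1$, the same lemma shows that a.a.s.\ $b_k(Y;\F_q)=W=b_k(Y;\Q)$ for every prime $q$. By the universal coefficient theorem, neither $H_k(Y;\Z)$ nor $H_{k-1}(Y;\Z)$ then has torsion.
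\end{proof}

\section{Torsion above the threshold}\label{above}

If $t_\Z<1$ and $\Lambda_\Q=0$, then $\Lambda_{\F_q}>0$ for some prime $q$, and Theorem \ref{lln} gives $q$-torsion a.a.s. So in this section we assume $\Lambda_\Q>0$, and take $L(X)$ over $\Q$. Fix $i$ with $c_i>0$.

\begin{lemma}\label{shadow}
There is $a>0$ such that, for large $n$, each $k$-simplex $\phi$ has $\bP(\pa\phi\in L(X))\geq a$.
\end{lemma}

\begin{proof}
Realize $X\cap\cT$ as the support of a Poisson process. With probability $\e$, independently, remove each point of dimension $i$ and record a uniformly random $k$-face of it. Let $X_1$ be the support of the remaining points and $X_2$ the set of recorded faces. These are independent random hypergraphs satisfying (\ref{window}), and $L(X_1\cup X_2)\su L(X)$.

For small $\e$ the constant $\Lambda_1$ of $X_1$ is positive. Adding $X_2$ increases $\Phi$ by a positive multiple of $w^{k+1}$, so the constant $\Lambda_2$ of $X_1\cup X_2$ exceeds $\Lambda_1$. By Proposition \ref{dimL},
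$$\E\big[\dim L(X_1)+|X_2|-\dim L(X_1\cup X_2)\big]=(\Lambda_2-\Lambda_1+o(1))N.$$
The quantity in brackets is at most the number of $\phi\in X_2$ with $\pa\phi\in L(X_1\cup(X_2\sm\{\phi\}))$. The expectation of that number is at most $\E|X_2|\cdot\bP(\pa\phi\in L(X))$, and $\E|X_2|=O(N)$.
\end{proof}

Next we build a thickened M\"obius strip. Let $h=4k$, and put
$$\phi_j=\{j,\dots,j+k\}\quad(1\leq j\leq h),\qquad \sigma_j=\{j,\dots,j+k-1\}\quad(1\leq j\leq h+1).$$
Identify the vertices of $\sigma_{h+1}$ with those of $\sigma_1$ by a bijection. The only sites lying in two of the $\phi_j$ are then $\sigma_1,\dots,\sigma_h$. Let $E$ be the set of all other sites of the $\phi_j$. Orient the $\phi_j$ so that $\sigma_2,\dots,\sigma_h$ cancel in $\pa\sum\phi_j$. The coefficient of $\sigma_1$ is $0$ or $\pm2$, and composing the bijection with a transposition exchanges the two cases. So we can arrange that
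$$\pa\sum_j\phi_j=2\sigma_1+b,\qquad b\text{ an integer chain supported on }E .$$

Enlarge each $\phi_j$ to an $i$-simplex $\tau_j$ by adding $i-k$ vertices of its own, and let $\Gamma=\{\tau_1,\dots,\tau_h\}$. It has $h(i+1-k)$ vertices, and any $u$ of its members span at least $u(i+1-k)$ vertices. Let $J$ be the set of sites $\sigma$ with $\sigma_j\cap\sigma_{j+1}\su\sigma\su\tau_j$ for some $j$. It is disjoint from $E$. The sites of $J$ in $\tau_j$ are exactly those containing $\sigma_j\cap\sigma_{j+1}$. So the cochain $\one_J$ vanishes modulo $2$ on every $(k-1)$-cycle in $\tau_j$.

Call a copy of $\Gamma$ on the vertices $\{1,\dots,n\}$ \emph{ready} for $X$ if no member of $X\cap\cT$ contains a site of $J$, and $\pa(0*\sigma)\in L(X)$ for every $\sigma\in E$. Here $0*\sigma$ is the cone with apex the vertex $0$.

\begin{lemma}\label{ready}
For large $n$, a given copy of $\Gamma$ is ready for $X$ with probability bounded away from $0$.
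\end{lemma}

\begin{proof}
Let $U(\sigma)$ be the indicator that no member of $X\cap\cT$ contains $\sigma$. Put $f=U-e^{-c}$ and $g(\sigma)=\one\{\pa(0*\sigma)\in L(X)\}$. By symmetry, the required probability is the expectation of the average of
$$\prod_{\sigma\in J}U(\sigma)\prod_{\sigma\in E}g(\sigma)$$
over all placements of $\Gamma$. We may average over all maps of the vertices, as non-injective maps have proportion $O(1/n)$.

Replace the factors $U(\sigma)$ by $e^{-c}$ one at a time. Each error is an average of $f(x_1,\dots,x_k)$ times a product of functions with values in $[0,1]$, none of which depends on all of $x_1,\dots,x_k$. By $k$ applications of the Cauchy--Schwarz inequality, the $2^k$th power of the error is at most the average of
$$\prod_{\omega\in\{0,1\}^k}f(x_1^{\omega_1},\dots,x_k^{\omega_k})$$
over all vertices $x_1^0,x_1^1,\dots,x_k^0,x_k^1$. The expectation of this average tends to $0$, because the values of $U$ at $2^k$ distinct sites are asymptotically independent with mean $e^{-c}$.

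So the required probability is $e^{-c|J|}\,\E\prod_{\sigma\in E}g(\sigma)+o(1)$. By the Harris inequality and Lemma \ref{shadow}, this is at least $e^{-c|J|}a^{|E|}+o(1)$.
\end{proof}

\begin{prop}\label{mobius}
If $\Lambda_\Q>0$, then $H_{k-1}(Y;\Z)$ has $2$-torsion with probability bounded away from $0$.
\end{prop}

\begin{proof}
Let $V$ count the copies $\Gamma\su X$ that are ready for $X\sm\Gamma$. Given such a copy, put $\zeta=\pa(0*\sigma_1)$. Since $2\sigma_1+b$ is a cycle,
$$2\zeta=(2\sigma_1+b)-\pa(0*b)\in L(X).$$
So a nonzero multiple of $\zeta$ is an integral boundary in $Y$. On the other hand, $\one_J$ vanishes modulo $2$ on all boundaries in $Y$, and is odd on $\zeta$. Thus $[\zeta]\in H_{k-1}(Y;\Z)$ has finite even order.

A copy that is ready for $X$ is disjoint from $X$, so it is also ready for $X\sm\Gamma$. The latter event is independent of the event $\Gamma\su X$. There are order $n^{h(i+1-k)}$ copies, and $p_i$ has order $n^{-(i+1-k)}$. So by Lemma \ref{ready}, $\E V$ is bounded away from $0$. Two copies with $u$ common members span at most $(2h-u)(i+1-k)$ vertices, so $\E V^2=O(1)$. The inequality $\bP(V>0)\geq(\E V)^2/\E V^2$ finishes the proof.
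\end{proof}

Lemma \ref{bubbles} and Propositions \ref{sub} and \ref{mobius}, with the opening paragraph of this section, prove Theorem \ref{sharp}.

\section{The homology when $\beta$ is an integer}\label{integer}

It remains to place the walls inside the window. For $k\geq2$ they lie entirely below the threshold, although for $k=2$ the margin is small.

\begin{lemma}\label{margin}
If $k\geq2$ and $c_i\leq1/(i+1-k)!$ for all $i$, then $t_\Z>1$.
\end{lemma}

\begin{proof}
Fix any field, and put $j=i+1-k$ and $v=1-w$. If $\pa\sigma$ is spanned by the boundaries of the sites of $S$, then each facet of $\sigma$ lies in a site of $S$. Inside an $i$-simplex each facet lies in $j$ sites other than $\sigma$, and these sets of sites are disjoint. So $\pi_i(w)\leq(1-v^j)^k\leq(1-v^j)^2$. By (\ref{der}),
$$\Phi'(w)\leq w^2\sum_{j\geq1}\frac{(1+v+\dots+v^{j-1})^2}{j!}=w^2\sum_{u\geq0}a_uv^u .$$
Here all $a_u\geq0$, and $a_0=e-1$, $a_1=2e-4$, $a_2=3e-7$, $\sum a_u=2e$. So the last series is at most $a_0+a_1v+a_2v^2+(12-4e)v^3$. Integrating,
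$$\Phi(w)\leq\frac{2e}{3}w^3-\frac{18-4e}{4}w^4+\frac{29-9e}{5}w^5-\frac{12-4e}{6}w^6 .$$
Keep the first five terms of the series for $\psi$, and round each resulting coefficient down:
\begin{align*}
\frac{\psi(w)-\Phi(w)}{w^2}&\geq0.5-1.646w+1.865w^2-0.858w^3+0.22w^4\\
&=0.22(w^2-1.95w+0.9)^2+(0.63245w^2-0.8738w+0.3218).
\end{align*}
The last quadratic has minimum greater than $0.01$. Since $\psi(w)\leq w^2$, we get $\Phi\leq0.99\,\psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{walls}]
We have $N_ip_i\sim n^{\beta_i-k}/(i+1-k)!$, which gives the stated values of $c_i$. Hence $\Phi(1)=k!\,d$. Also $N\sim n^k/k!$, and $p_{k-1}$ is $1$ if $\alpha_{k-1}=0$ and tends to $0$ otherwise.

Increasing all the $\alpha_i$ by $1/2$ gives a random complex with $\beta=k-1/2$, which can be coupled as a subcomplex of $Y$. By the theorem of \cite{fn} quoted in Section \ref{intro}, it a.a.s.\ has a full $(k-2)$-skeleton and no reduced integral homology below dimension $k-1$. The same then holds for $Y$.

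For $k<j\leq r+1$, condition (\ref{window}) holds with $j$ in place of $k$ and with all limits equal to $0$. By Theorem \ref{sharp}, a.a.s.\ $H_j(Y;\Z)=0$ and $H_{j-1}(Y;\Z)$ is free. The group $H_{k-1}(Y;\Z)$ is free if $k=1$. If $k\geq2$ it is a.a.s.\ free by Lemma \ref{margin} and Theorem \ref{sharp}, which also give $\Lambda_\Q=0$ and the Poisson limit of $b_k$. The other limits come from Theorem \ref{lln}.

We check that $d'+\Lambda_\Q/k!>0$. If $c=0$ then $\beta=\beta_{k-1}$, so $\alpha_{k-1}=0$ and $d'=1/k!$. If $c>0$, take $w=1-e^{-c}$. The polynomial $\Phi'$ is nonconstant and at most $c$ on $[0,1]$, so $\Phi(w)>\Phi(1)-ce^{-c}$. Also $\psi(w)=1-e^{-c}-ce^{-c}$. Hence $\Lambda_\Q>\Phi(1)-1+e^{-c}$, which is the required inequality.

Finally let $k=1$. Then $\Phi'(w)=\sum_ic_i(1-(1-w)^i)\leq\kappa w$ and $\psi'(w)\geq w$, and both are equalities to first order at $0$. So $\Lambda_\Q>0$ if and only if $\kappa>1$.
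\end{proof}

\end{document}
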